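# Categorical action of extended affine braid groups on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $(-2)$-curves and the Picard group of a smooth surface define an extended affine braid group, in general of Kac–Moody type. We prove that its action on the derived category is faithful, for every configuration of curves and in every characteristic. On a projective surface its image consists of all autoequivalences that fix a general point. This proves a conjecture of Uehara on generators of autoequivalence groups, and also determines the relations.

## Introduction

Khovanov and Seidel [KS] showed that the braid group acts faithfully on complexes of projective modules over a quiver algebra. Gadbled, Thiel and Wagner [GTW] did the same for the extended braid group of affine type $A$, using a trigraded algebra $R_n$ attached to a cyclic quiver. Both proofs identify dimensions of morphism spaces with intersection numbers of arcs in a punctured disk.

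Up to signs, $R_n$ is the Ext-algebra of $n$ spherical objects on the minimal resolution of an $A_{n-1}$ singularity. There the group acts through line bundles and through twists along the exceptional curves. These functors make sense on any smooth surface $X$. They satisfy the relations of a group $\hat{\mathcal B}_X$ defined by $\operatorname{Pic}X$ and the dual graph of the $(-2)$-curves. A chain gives the group of [GTW], up to its centre. An affine Dynkin graph gives a double affine braid group, and a general graph gives a version of van der Lek's extended Artin group [L]. One would like to know both the kernel and the image of this action.

For one twist per curve, faithfulness is due to Seidel and Thomas [ST] in type $A$ and to Brav and Thomas [BT] in types $ADE$. For the whole group in type $A$, the image was found by Ishii and Uehara [IU] and the kernel by Ishii, Ueda and Uehara [IUU]. These results were applied to projective surfaces with type $A$ configurations in [BP, U]. The recent preprints [O1, O2] treat arbitrary Artin groups, and [O2] gives each of them a faithful action on a framed zigzag category. They do not cover the groups considered here: already the double affine Weyl groups are not Coxeter groups (see the discussion in [IR]).

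We answer both questions with no assumption on the curves. The ground field $\Bbbk$ is algebraically closed, of any characteristic.

**Theorem.** *Let $X$ be a smooth projective surface, or a formal surface in the sense of §2.1.*

- *The category $D^b(X)$ carries a weak action of $\hat{\mathcal B}_X$. On the classes of sheaves supported on the curves, it induces the affine reflection representation.*
- *The action is faithful.*
- *If $X$ is projective, the image is the group of all autoequivalences that fix $\mathcal O_x$ for every $x$ in some dense open subset.*

Every finite graph without loops occurs on a formal surface, and Proposition 5.4 is the formal version of the last point. The faithfulness theorem of [GTW] is recovered in Remark 5.6. We use no grading, so our linear representation has no Laurent parameters.

**Corollary.** *Let $X$ be a smooth complex projective surface with $K_X\not\equiv0$ and with no relatively minimal elliptic fibration. Then*
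$$\operatorname{Aut}D^b(X)\cong(\hat{\mathcal B}_X\rtimes\operatorname{Aut}X)\times\mathbb Z .$$

That the right-hand side generates is the conjecture of [U].

We replace arcs in a disk by support cycles on $X$. Their intersection numbers bound dimensions of morphism spaces from below, and these bounds contract a simplicial complex on which the group acts. Measuring a complex by the generic lengths of its cohomology sheaves goes back to [IU]. Three further ideas come from [O1]: filtering by an extreme layer, comparing its multiplicities with their harmonic extension, and excluding an isolated null layer. No result of [O1, O2] is used.

Section 1 defines the groups and Section 2 their action. Section 3 proves the lower bounds, and Section 4 draws their combinatorial consequences. The kernel and the image are determined in Section 5.

## 1. Braid groups

### 1.1. Generators and relations

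Let $P$ be an abelian group with elements $C_i$ and homomorphisms $L\mapsto L\cdot C_i\in\mathbb Z$, for $i\in I$. Assume that $C_i\cdot C_i=-2$ and that $C_i\cdot C_j=C_j\cdot C_i\ge0$ for $i\ne j$. The group $\hat{\mathcal B}(I,P)$ has generators $t_L$ ($L\in P$) and $\sigma_{i,r}$ ($i\in I$, $r\in\mathbb Z$), and relations
$$t_Lt_{L'}=t_{L+L'},\qquad t_L\sigma_{i,r}t_L^{-1}=\sigma_{i,r+L\cdot C_i},\qquad \sigma_{i,r-1}\sigma_{i,r}=t_{C_i},\tag{1.1}$$
$$\begin{aligned}\sigma_{i,r}\sigma_{j,s}&=\sigma_{j,s}\sigma_{i,r}&&\text{if }C_i\cdot C_j=0,\\ \sigma_{i,r}\sigma_{j,s}\sigma_{i,r}&=\sigma_{j,s}\sigma_{i,r}\sigma_{j,s}&&\text{if }C_i\cdot C_j=1.\end{aligned}\tag{1.2}$$
For a surface $X$, the group $\hat{\mathcal B}_X$ is obtained from $P=\operatorname{Pic}X$ and the set of all smooth rational curves of self-intersection $-2$.

**Lemma 1.1.** *Let $P\to P'$ respect the elements $C_i$ and the pairings. If $g\in\hat{\mathcal B}(I,P)$ maps to an element $t_{L'}$ of $\hat{\mathcal B}(I,P')$, then $g=t_L$ for some $L\in P$.*

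*Proof.* Let $Q$ be the free abelian group on the $C_i$. Let $L\in P$ act on $\hat{\mathcal B}(I,Q)$ by fixing the $t_q$ and sending $\sigma_{i,r}$ to $\sigma_{i,r+L\cdot C_i}$. The pairs $(t_q,-q)$ form a central subgroup of $\hat{\mathcal B}(I,Q)\rtimes P$, with quotient $\hat{\mathcal B}(I,P)$. The same holds for $P'$. So the hypothesis says that the first coordinate of $g$ is some $t_q$. ∎

### 1.2. Spherical configurations

Put $\sigma_i=\sigma_{i,-1}$. If $P\to\mathbb Z^I$ is onto, our presentation reduces to Bernstein's. It consists of the braid relations among the $\sigma_i$, together with
$$\sigma_it_L=t_L\sigma_i\quad(L\cdot C_i=0),\qquad \sigma_it_L\sigma_i=t_{L+C_i}\quad(L\cdot C_i=1).$$

A finite subset $J\subset I$ is *spherical* if its intersection form is negative definite, that is, if it is a union of $ADE$ diagrams. Write $W_J$ for its Weyl group, and $\sigma_w$ for the positive lift of $w\in W_J$. To each component of $J$, with highest root $Z$ and corresponding reflection $s_Z$, attach a new index $0$ and the element $\sigma_0=\sigma_{s_Z}^{-1}t_Z$. This gives a union $\tilde J$ of affine diagrams. For $F\subset\tilde J$, let $B_F$ be generated by the $\sigma_f$, $f\in F$. The set $F$ is spherical when it contains no whole component of $\tilde J$.

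If $J$ is connected, $\hat{\mathcal B}(J,\mathbb Z^J)$ is the usual extended affine braid group. In it the $\sigma_i$, $i\in\tilde J$, satisfy the braid relations of $\tilde J$, and $B_{\tilde J}$ is the preimage of the affine Weyl group under the map to $W_J\ltimes\mathbb Z^J$ [M, Ch. 3].

## 2. Action on a derived category

### 2.1. Formal surfaces

A *formal surface* is a Noetherian formal scheme $X$ which is locally the completion of a smooth surface along a curve, subject to two conditions. Its underlying reduced scheme is a projective curve $C=\bigcup_{i\in I}C_i$, and $\omega_X\cdot C_i=0$ for all $i$. By adjunction, each $C_i$ is a $(-2)$-curve or has $C_i^2\ge0$. Curves of the second kind belong to no spherical subset.

To realize a given graph, take for each vertex the completion of $T^*\mathbb P^1$ along its zero section. For each edge, glue two of these at a point by exchanging base and fibre coordinates.

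Let $X$ be a formal surface, and let $\mathcal D=D^b_{\rm coh}(X)$ with its standard t-structure. An object is *compact* if its cohomology is killed by a power of the ideal of $C$. Compact objects form a thick subcategory $\mathcal N$. We write $\hom^n(A,B)=\dim\operatorname{Hom}(A,B[n])$, and $\chi$ for the alternating sum.

A torsion sheaf $A$ has a cycle $\operatorname{cyc}A$. It is an effective combination of the $C_i$ and of *branches*, that is, formal curves through closed points which are not contained in $C$. For a complex $E$ with torsion cohomology, $\ell_i(E)$ denotes the coefficient of $C_i$ in $\operatorname{cyc}H^0E$. At each closed point $x$ choose a smooth branch $D_x$, transversal to $C$ if $C$ is smooth at $x$.

We use the following standard facts. If $A$ is compact, $\operatorname{Hom}^n(A,B)$ is finite-dimensional and dual to $\operatorname{Hom}^{2-n}(B,A\otimes\omega_X)$. Ext groups between sheaves vanish in degrees above $2$. Hence the $\operatorname{Ext}^1$ terms survive in the spectral sequence computing $\operatorname{Hom}^*(N,E)$ from cohomology sheaves, and
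$$\hom^1(N,E)\ge\hom^1(H^0N,H^0E).\tag{2.1}$$
For torsion sheaves with no common branch, dévissage gives
$$\hom^1(A,B)\ge-\chi(A,B)=\operatorname{cyc}A\cdot\operatorname{cyc}B.\tag{2.2}$$
Near almost every $x\in C_i$, a given torsion sheaf is an iterated extension of copies of $\mathcal O_{C_i}$. So for a torsion complex $E$,
$$\hom^{n+1}(\mathcal O_{D_x},E)=\ell_i(E[n])\quad\text{for all $n$ and almost all }x\in C_i.\tag{2.3}$$

### 2.2. Categorical and linear representations

For a spherical object $S$, let $T_SE$ be the cone of $R\!\operatorname{Hom}(S,E)\otimes S\to E$.

**Proposition 2.1.** *Let $X$ be projective or formal. The assignments $t_L\mapsto L\otimes-$ and $\sigma_{i,r}\mapsto T_{\mathcal O_{C_i}(r)}$ define a weak action of $\hat{\mathcal B}_X$ on $D^b(X)$. Attach to a sheaf $A$ supported on the curves the class $\operatorname{cyc}A+\chi(A)\delta$ in $\Lambda=\bigoplus\mathbb ZC_i\oplus\mathbb Z\delta$, where $\delta$ pairs to zero with everything. On $\Lambda$, the element $\sigma_{i,r}$ acts by the reflection in $C_i+(r+1)\delta$, and $t_L$ acts by $z\mapsto z+(L\cdot z)\delta$.*

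*Proof.* The twists are invertible and satisfy (1.2) by [ST]. The first two relations in (1.1) are clear. The third is [IU, Lemma 4.15]. In both settings it is an instance of the factorization theorem of [HS]: the twist of the spherical functor $D^b(C_i)\to D^b(X)$, which is $\mathcal O(C_i)\otimes-$, is the product of the twists along the exceptional pair $(\mathcal O(r-1),\mathcal O(r))$. The formulas on $\Lambda$ follow from Riemann–Roch. ∎

In type $A_{n-1}$ this is the homological representation of [GTW] at $t=q=1$.

The element $\sigma_0$ acts as $T_{\mathcal O_Z}$. Indeed $\sigma_{s_Y}^{-1}t_Y$ acts as $T_{\mathcal O_Y}$ for every positive root $Y$ of a spherical $J$. For $Y=C_j$ this is (1.1). If $Y\cdot C_j=1$ and $Y'=Y+C_j$, then
$$\sigma_{s_{Y'}}^{-1}t_{Y'}=\sigma_j^{-1}(\sigma_{s_Y}^{-1}t_Y)\sigma_j .$$
Moreover $\sigma_j\mathcal O_{Y'}\cong\mathcal O_Y$, by the sequence $0\to\mathcal O_{C_j}(-1)\to\mathcal O_{Y'}\to\mathcal O_Y\to0$. The claim follows by induction on the height.

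Until Theorem 5.5, $X$ is formal. For $J\subset I$, let $G_J\subset\hat{\mathcal B}_X$ be generated by all the $t_L$ and by the $\sigma_{j,r}$ of the $(-2)$-curves in $J$. Put $C_J=\bigcup_{j\in J}C_j$.

### 2.3. Perverse hearts

Let $J$ be spherical, and let $\Sigma$ be the union of $C_J$ and finitely many other points. The formal neighbourhood of each component of $C_J$ resolves a rational double point [A]. In particular $\omega_X$ is trivial near $\Sigma$.

The globally generated compact sheaves supported on $\Sigma$ have no $H^1$, so they form a torsion class $\mathcal T$. Tilting gives a heart
$$\mathcal A_\Sigma=\{Y\in\mathcal D^{[0,1]}:\operatorname{Hom}(\mathcal T,H^0Y)=0,\ H^1Y\in\mathcal T\}.$$
We write $\mathcal D_\Sigma^{\ge0}$ and $H^n_\Sigma$ for its t-structure and its cohomology, and we use the subscript $J$ when $\Sigma=C_J$. Note that $\mathcal D_\Sigma^{\ge0}\subset\mathcal D^{\ge0}$. By duality, $\operatorname{Hom}^n$ vanishes for $n>2$ between two objects of $\mathcal A_\Sigma$ if one of them is compact.

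The compact objects of $\mathcal A_\Sigma$ supported on $\Sigma$ form a Serre subcategory $\mathcal F$. It is the shift by $[-1]$ of the category of finite length perverse sheaves of [VdB, §3]. Its simple objects are:

- $S_j=\mathcal O_{C_j}(-1)$, for $j\in J$;
- $S_0=\mathcal O_Z[-1]$, for each component of $J$;
- $\mathcal O_x[-1]$, for the isolated points $x$ of $\Sigma$.

The $S_i$ form a configuration of spherical objects of shape $\tilde J$, and $\sigma_i$ acts as $T_i=T_{S_i}$. For $x$ in a connected component of $\Sigma$, the object $\mathcal O_x[-1]$ contains each simple of that component with a multiplicity $\delta_i>0$ independent of $x$.

Let $F\subset\tilde J$ be spherical. Put $S_F=\bigoplus_{f\in F}S_f$, and let $\mathcal N_F$ be the triangulated category generated by the $S_f$. We need the following result of Brav and Thomas [BT, Proposition 3.1 and proof of Theorem 3.1]. If $\beta$ is a positive braid of type $F$ with $r$ Garside factors, then the top degree of $\operatorname{Hom}^*(S_F,T_\beta S_F)$ is $r+2$, and $T_\beta S_F$ determines $\beta$. Consequently a braid of type $F$ that fixes all the $S_f$ is trivial.

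**Lemma 2.2.** *Let $F\subset\tilde J$ be spherical, with longest element $w_0$, and let $i\in\tilde J$.*

1. *$T_i$ preserves $\mathcal D^{\ge0}_\Sigma$. If $E\in\mathcal D_\Sigma^{\ge0}$ and $\operatorname{Hom}(S_i,E)=0$, then $T_i^{-1}E\in\mathcal D_\Sigma^{\ge0}$.*
2. *If $E$ has a summand $S_F[-p]$, one cannot apply an infinite sequence of functors $T_f^{-1}$, $f\in F$, to $E$ and stay in $\mathcal D_\Sigma^{\ge0}$.*
3. *$T_{w_0}$ permutes the $S_f$ and shifts them by $[-1]$.*
4. *Let $Y\in\mathcal A_\Sigma$ satisfy $\operatorname{Hom}(Y,S_F)=0$. Then $T_wY\in\mathcal A_\Sigma$ for all $w\in W_F$, and $\operatorname{Hom}^2(S_f,T_wY)=0$ if $s_fw>w$.*

*Proof.* (1) For $Y\in\mathcal A_\Sigma$ the evaluation $\operatorname{Hom}(S_i,Y)\otimes S_i\to Y$ is injective, because $S_i$ is simple. So $T_iY\in\mathcal D_\Sigma^{[0,1]}$, with $H^1_\Sigma T_iY=\operatorname{Hom}^2(S_i,Y)\otimes S_i$. The second claim follows from the triangle
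$$T_S^{-1}E\to E\to R\!\operatorname{Hom}(S,E)\otimes S[2].\tag{2.4}$$

(2) If $T_\beta^{-1}S_F[-p]\in\mathcal D_\Sigma^{\ge0}$, then $\operatorname{Hom}^n(S_F,T_\beta S_F)=0$ for $n>p+2$ by duality. This bounds the length of the positive braid $\beta$.

(3) For adjacent $f,f'$ one has $T_fT_{f'}S_f\cong S_{f'}$. The usual reduction to rank two gives $T_wS_f\cong S_{f'}$ whenever $w$ sends the simple root $f$ to the simple root $f'$. Apply this to $w=w_0s_f$ and use $T_fS_f=S_f[-1]$.

(4) If $s_fw>w$, write $w_0=us_fw$ with lengths adding. By (1) and (3), the object $T_w^{-1}S_f=T_{w_0}^{-1}T_uS_f[-1]$ lies in $\mathcal N_F\cap\mathcal D_\Sigma^{\ge0}$. Hence $\operatorname{Hom}(T_wY,S_f)=0$. Now use duality, the computation in (1), and induction on $w$. ∎

## 3. Dimensions of Hom-spaces and intersection numbers

### 3.1. Removing orthogonal layers

**Lemma 3.1.** *Let $E\in\mathcal D_\Sigma^{\ge0}$ and $M=H^0_\Sigma E$. Let $N\in\mathcal D$ be such that $Y_j=H^j_\Sigma N$ is compact for $j>0$. Let $r_n$ be the rank of $\operatorname{Hom}^n(N,M)\to\operatorname{Hom}^n(N,E)$, and assume that $r_n=0$ for $n\le0$. Suppose given real numbers $\phi_j$ for $j\ge0$, nonnegative for $j>0$, with the following property:*

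$(*)$ *if $\operatorname{Hom}(Y_j,M)=0$, then $\hom^1(Y_j,M)\ge\phi_j$, with equality only if $\chi(Y_j,M)=-\phi_j$.*

*Then $r_1\ge\phi_0$.*

*Proof.* Let $j\ge0$, and suppose that $\operatorname{Hom}^*(Y_{j'},M)=0$ for all $j'>j$. Let $N'$ be the truncation of $N$ in degrees $\le j$. Then $\operatorname{Hom}^*(N,M)=\operatorname{Hom}^*(N',M)$. For $n=0,1$, both maps
$$\operatorname{Hom}^n(Y_j,M)\to\operatorname{Hom}^{n-j}(N',M)\to\operatorname{Hom}^{n-j}(N',E)$$
are injective for degree reasons. The second one factors through $\operatorname{Hom}^{n-j}(N,E)$, so $\hom^n(Y_j,M)\le r_{n-j}$. In particular $\operatorname{Hom}(Y_j,M)=0$.

If $j>0$, we also get $\hom^1(Y_j,M)=0$. Then $(*)$ gives $\phi_j=0=\chi(Y_j,M)$, so $\operatorname{Hom}^2(Y_j,M)$ vanishes too. We may therefore descend to $j=0$, where $r_1\ge\hom^1(Y_0,M)\ge\phi_0$. ∎

### 3.2. A layer of finite length

Call a morphism *compact* if it factors through a compact object.

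**Proposition 3.2.** *Let $E\in\mathcal D_\Sigma^{\ge0}$ have $H^0_\Sigma E\in\mathcal F$, and let $F\subset\tilde J$ be spherical. Let $\xi\in K_0(\mathcal F)\otimes\mathbb R$ satisfy $\chi(S_f,\xi)=0$ for $f\in F$. Assume that for each $h\in B_F$ with $hE\in\mathcal D_\Sigma^{\ge0}$,*
$$[H^0_\Sigma hE]=\xi+\sum_{f\in F}u_f[S_f]\qquad\text{with all }u_f>0.$$
*Let $N\in\mathcal D$ be such that, for $j>0$, the object $H^j_\Sigma N$ is compact and $\chi(H^j_\Sigma N,\xi)\le0$. If all compact morphisms $N\to E[n]$ with $n\le0$ vanish, then the compact morphisms $N\to E[1]$ form a space of dimension at least $-\chi(H^0_\Sigma N,\xi)$.*

*Proof.* Adding $S_F[-p]$ to $E$, with $p\gg0$, changes neither the hypotheses nor the conclusion. The same is true of applying an element of $B_F$ to both $N$ and $E$, since this changes objects only modulo $\mathcal N_F$. By Lemma 2.2(1),(2) we may thus assume that every $S_f$ embeds in $M=H^0_\Sigma E$.

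We check $(*)$ for $\phi_j=-\chi(Y_j,\xi)$. Let $Y\in\mathcal A_\Sigma$ satisfy $\operatorname{Hom}(Y,M)=0$, so that $\operatorname{Hom}(Y,S_F)=0$. Choose $w\in W_F$ with $\chi(T_wY,S_f)\le0$ for all $f\in F$. By Lemma 2.2, $T_wY\in\mathcal A_\Sigma$ and $T_wM\in\mathcal D_\Sigma^{\ge0}$, and $M'=H^0_\Sigma T_wM$ equals $H^0_\Sigma T_wE$. Hence
$$\hom^1(Y,M)\ge\hom^1(T_wY,M')\ge-\chi(T_wY,M')=-\chi(Y,\xi)-\sum_f u_f\,\chi(T_wY,S_f).$$
This is at least $-\chi(Y,\xi)$. Equality forces $\chi(T_wY,S_f)=0$ for all $f$. Then $\chi(Y,S_f)=0$ for all $f$, and $\chi(Y,M)=\chi(Y,\xi)$. Lemma 3.1 concludes. ∎

### 3.3. Admissible complexes

A torsion complex $E$ is *admissible* if $E\in\mathcal D^{\ge0}$ and $H^0E$ has no nonzero subsheaf of finite length.

**Proposition 3.3.** *Let $J\subset I$ be spherical and let $E$ be admissible. Let $\xi$ be an effective real cycle with $\xi\cdot C_j=0$ for $j\in J$. Assume that for each $h\in G_J$ with $hE$ admissible,*
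$$\operatorname{cyc}H^0hE=\xi+\sum_{j\in J}u_jC_j\qquad\text{with all }u_j>0.$$
*Let $N$ be a torsion complex with no branch in common with $E$. Assume that $H^nN$ is compact for $n\neq0$, and that $\operatorname{cyc}H^nN\cdot\xi\ge0$ for $n>0$. If $\operatorname{Hom}^{\le0}(N,E)=0$, then*
$$\hom^1(N,E)\ge\operatorname{cyc}H^0N\cdot\xi .$$

*Proof.* We may apply an element of $G_J$ to both objects. We may also add to $E$ a compact object supported on $C_J$ and placed in very high degree. The first two steps use these operations to arrange that
$$E\in\mathcal D_J^{\ge0}\qquad\text{and}\qquad\operatorname{Hom}(S_i,E)\ne0\ \text{ for all }i\in\tilde J.\tag{3.1}$$

*Step 1.* Choose $E$ in its orbit to be admissible with $\sum u_j$ minimal. Twist it by a line bundle which is so negative on $C_J$ that $\operatorname{Hom}(\mathcal T,H^0E)=0$. Then $E\in\mathcal D_J^{\ge0}$.

For each $j\in J$, the sheaf $H^0E$ contains a line bundle on $C_j$. Let $A$ be a direct sum of copies of these, with $\operatorname{cyc}A\cdot C_j<0$ for all $j\in J$.

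Consider the elements $h\in B_{\tilde J}$ such that $h\mathcal F\subset\mathcal D^{[0,1]}$ and $h^{-1}E\in\mathcal D_J^{\ge0}$. The identity is one of them. For such an $h$, the heart $h\mathcal F$ is a tilt of the category of compact sheaves supported on $C_J$. So each simple object $hS_i$ is a sheaf or a sheaf shifted by $[-1]$. The torsion class of this tilt has no nonzero maps to $H^0E$, and therefore $A\in h\mathcal F$.

Suppose that some $hS_i$ is a sheaf with $\operatorname{Hom}(hS_i,E)=0$. Then $hT_i$ has the same two properties as $h$. The first holds because $T_iS_i=S_i[-1]$ and $T_iS_{i'}\in\mathcal F$ for $i'\ne i$. The second holds by Lemma 2.2(1). Passing from $h$ to $hT_i$ lowers the length of $h^{-1}A\in\mathcal F$ by
$$\chi(hS_i,A)=-\operatorname{cyc}hS_i\cdot\operatorname{cyc}A>0.$$
So the process stops, and we may fix $h$ such that every $hS_i$ which is a sheaf maps nontrivially to $H^0E$.

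*Step 2.* Let $F$ be the set of the remaining indices. It contains no whole component of $\tilde J$, because $A\in h\mathcal F$. So $F$ is spherical. Add $hS_F[-p]$ to $E$, with $p\gg0$.

Suppose that $\operatorname{Hom}(hS_f,E)=0$ for some $f\in F$, and write $hS_f=U[-1]$. The spherical sheaf $U$ contains no $\mathcal O_x$, since $U\to\mathcal O_x\to U$ would be a nonscalar endomorphism. We have $\operatorname{Hom}^{\le1}(U,E)=0$. By (2.4), $T_U^{-1}E$ lies in $\mathcal D^{\ge0}$, and its $H^0$ is the kernel of a map $H^0E\to U^{\oplus r}$. Thus $T_U^{-1}E$ is admissible, and the added summand still has no $H^0$. By minimality the image of this map has zero cycle, so it is zero.

Replacing $E$ by $T_U^{-1}E$ therefore leaves $H^0E$ unchanged. It keeps $h^{-1}E$ in $\mathcal D_J^{\ge0}$, by Lemma 2.2(1). By Lemma 2.2(2), such a replacement can be made only finitely often. Applying $h^{-1}$ at the end gives (3.1).

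*Step 3.* Put $M=H^0_JE$. We check $(*)$ for $\phi_n=\operatorname{cyc}H^nN\cdot\xi$. Let $Y=H^n_JN$ satisfy $\operatorname{Hom}(Y,M)=0$. By (3.1), $Y$ has no nonzero quotient in $\mathcal F$. So $Y$ is a sheaf, and $\operatorname{cyc}Y\cdot\xi=\phi_n$.

Apply Lemma 2.2(4) to the subset $J\subset\tilde J$. For $w\in W_J$ the object $T_wY$ lies in $\mathcal A_J$. By induction on $w$ it also lies in $\mathcal D^{\le0}$, since the $S_j$ are sheaves and the relevant $\operatorname{Hom}^2$ vanishes. So $T_wY$ is a sheaf. Choose $w$ with $\operatorname{cyc}T_wY\cdot C_j\ge0$ for all $j\in J$.

By Lemma 2.2(1), $T_wE$ is admissible and $H^0T_wM=H^0T_wE$. Now (2.2) gives
$$\hom^1(Y,M)\ge\hom^1(T_wY,H^0T_wE)\ge\phi_n+\sum_j u_j\operatorname{cyc}T_wY\cdot C_j\ge\phi_n .$$
Equality forces $\operatorname{cyc}Y\cdot C_j=0$ for all $j\in J$, and then $\chi(Y,M)=-\phi_n$. Lemma 3.1 concludes. ∎

## 4. Heights on chamber complexes

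This section is combinatorial. It will be applied twice.

### 4.1. A minimum principle

Let $I$ be a finite set. Give $\mathbb R^I$ a symmetric bilinear form with $e_i\cdot e_j\ge0$ for $i\ne j$, and call $i,j$ adjacent if $e_i\cdot e_j>0$. Call $J\subset I$ spherical if the form is negative definite on $\mathbb R^J$. We use two consequences of the Perron–Frobenius theorem.

- If $J$ is not spherical, there is a nonzero $\lambda\ge0$ in $\mathbb R^J$ with $\lambda\cdot e_i\ge0$ for all $i\in I$. If $J$ is connected, $\lambda$ can be taken positive on $J$.
- If $J$ is spherical and $u\in\mathbb R^J$ satisfies $u\cdot e_j\le0$ for all $j\in J$, then $u\ge0$.

Let $G$ be a group with subgroups $G_J$, increasing with $J\subset I$. We allow $G_I\ne G$. For each $i$ let $Gv_i$ be a $G$-orbit of *vertices of type $i$*, where $G_J$ fixes $v_i$ for $i\notin J$.

Put $c_0=\{v_i:i\in I\}$. The sets $gc_0$ are the *chambers*, and their subsets form a simplicial complex $\mathsf A$. A *residue of type $J$* is a set of chambers $gG_Jc_0$. Its *face* is $\{gv_i:i\notin J\}$.

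Consider a vector $b\in\mathbb N^I$ and functions $m_l$, $l\le0$, from vertices to $\mathbb N$. Assume that each vertex has $m_l=0$ for $l\ll0$, and that $m_l=0$ on $c_0$ for $l<0$. Let $\mathsf A_l$ be the full subcomplex on the vertices with $m_n=0$ for all $n<l$. When $l$ is fixed and $a\in\mathbb R^I$, we write
$$m=m_l,\qquad\partial_ia=a\cdot e_i+\delta_{l0}b_i,\qquad a(v)=a_{\operatorname{type}v}.$$

A *barrier at level $l$* is a triple $(R,\eta,a)$ as follows.

- $R$ is a residue, of type $J$ and with face $\tau$, which has a chamber in $\mathsf A_l$.
- $\eta$ is a subset of $\tau$, possibly empty.
- $a\ge0$, and $\partial_ia\ge0$ for every $i$ which is not a type of $\eta$.
- $m=a$ on $\tau$, and $m\ge a$ on every chamber of $R$ that lies in $\mathsf A_l$.

The barrier is *strict* if $J$ is spherical, $\partial_ja=0$ for $j\in J$, and $m>a$ at all vertices of these chambers outside $\tau$.

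The barrier *holds* if every vertex $v\in\mathsf A_l$ in the link of $\eta$ satisfies two conditions. First, $m(v)\ge a(v)$. Second, if $m(v)=a(v)$ and $v$ has type $i\notin J$ with $\partial_ia>0$, then $v\in\tau$.

We call $(m_l,b)$ a *height* if, for each $l\le0$:

**(H1)** every residue of spherical type whose face lies in $\mathsf A_l$ has a chamber in $\mathsf A_l$;

**(H2)** every strict barrier at level $l$ holds.

Fix a height.

**Lemma 4.1.** *Every barrier holds.*

*Proof.* We use induction on $|J|$. It suffices to treat any barrier obtained by increasing $a$ on $J$, because this does not decrease $\partial_ia$ for $i\notin J$.

If $J$ is not spherical, move $a$ along the ray $a+t\lambda$. If $J$ is spherical, move it along the segment to the vector $a'$ which agrees with $a$ outside $J$ and has $\partial_ja'=0$ for $j\in J$. Note that $a'\ge a$. In both cases the conditions $\partial_ia\ge0$ persist.

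Stop as soon as some chamber of $R$ in $\mathsf A_l$ has a vertex of type $j\in J$ with $m=a$. The subresidue of type $J\setminus\{j\}$ through this chamber then gives a barrier, and induction applies. If we never stop, then $J$ is spherical and $(R,\eta,a')$ is strict. ∎

**Lemma 4.2.** *Property (H1) is true for residues of every type.*

*Proof.* We use induction on $|J|$. Let $R$ have nonspherical type $J$ and face $\tau\in\mathsf A_l$. Let $n\le l$ be maximal such that $R$ has a chamber in $\mathsf A_n$, and suppose that $n<l$.

If $m_n>0$ at all vertices outside $\tau$ of all such chambers, then $(R,\emptyset,\epsilon\lambda)$ is a barrier at level $n$ for small $\epsilon>0$. This contradicts Lemma 4.1, since $m_n=0$ on $c_0$. So one of these vertices $v$ has $m_n(v)=0$, and $\tau\cup\{v\}\in\mathsf A_{n+1}$. By induction $R$ has a chamber in $\mathsf A_{n+1}$, a contradiction. ∎

Hence any simplex $\tau$ of $\mathsf A_l$ can serve as the face of a barrier, provided that $m=a$ on $\tau$, that $m\ge a$ on its link in $\mathsf A_l$, and that $a$ satisfies the third condition.

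**Proposition 4.3.** *Put $a_i=m_0(v_i)$, and suppose that $\partial_ja>0$ at level $0$ for all $j\in J$. Then every residue of type $J$ whose face is contained in $c_0$ contains $c_0$.*

*Proof.* Let $R$ be the residue and $\eta$ its face. The barrier $(\{c_0\},\eta,a)$ shows that $m\ge a$ on the link of $\eta$ in $\mathsf A_0$. By Lemma 4.2, $R$ has chambers in $\mathsf A_0$. Choose one, $c$, for which $\tau=\{v\in c:m(v)=a(v)\}$ is as large as possible. Let $R'\subset R$ be a residue through $c$ with face $\tau$.

If a type $j$ is missing from $\tau$, then $(R',\eta,a+\epsilon e_j)$ is a barrier for small $\epsilon>0$. It gives $m(v_j)>a_j$, which is false. So $\tau=c$. The equality clause for $(R',\eta,a)$ now gives $c_0=c$. ∎

### 4.2. Contractibility and stabilizers

From now on in this section $I$ is connected. We use a standard criterion [HV, §2.1]. The inclusion of a full subcomplex $\mathsf B'\subset\mathsf B$ is a homotopy equivalence if, for every nonempty simplex $\zeta$ disjoint from $\mathsf B'$, the link of $\zeta$ meets $\mathsf B'$ in a contractible complex.

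**Lemma 4.4.** *Let $\tau$ be a nonempty simplex of $\mathsf A_l$. Let $a$ have positive coordinates, with $m=a$ on $\tau$ and $\partial_ja\ge0$ for all types $j$ outside $\tau$. Let $L(\tau,a)$ be the full subcomplex of the link of $\tau$ in $\mathsf A_l$ where $m<a$. Then $L(\tau,a)$ is empty or contractible.*

*Proof.* We use induction on the codimension of $\tau$. Assume that $L=L(\tau,a)$ is nonempty.

For $0\le t<1$, let $a^t$ equal $a$ on the types of $\tau$ and $ta$ on the others. For $j$ outside $\tau$ we have $\partial_ja^t\ge0$, with strict inequality if $j$ is adjacent to a type of $\tau$.

Filter $L$ by the finitely many values $t=m(v)/a(v)$. Let $t_0$ be the least value and $L_0$ the full subcomplex where it is attained. Let $\zeta$ be a nonempty simplex whose vertices all have value $t>t_0$. Then $L(\tau\cup\zeta,a^t)$ is nonempty, by Lemma 4.1 with $\eta=\tau$. It is contractible by induction. Hence $L\simeq L_0$, and it remains to show that $L_0$ is a cone.

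Let $\zeta$ be a maximal simplex of $L_0$. Let $K(\zeta)$ be the set of types outside $\tau$ which can be joined to a type of $\tau$ by a path avoiding the types of $\zeta$. For $j\in K(\zeta)$, let $d(j)$ be the least length of such a path. Since $I$ is connected, some type $k$ of $\zeta$ is adjacent to $K(\zeta)$ or to a type of $\tau$. Put
$$a'=a^{t_0}+\sum_{j\in K(\zeta)}\epsilon^{d(j)}e_j .$$
For small $\epsilon>0$ we have $\partial_ja'\ge0$ outside $\tau$, and $\partial_ka'>0$. By maximality of $\zeta$, we also have $m\ge a'$ on the link of $\tau\cup\zeta$ in $\mathsf A_l$. By Lemma 4.1, $L_0$ has no vertex with type in $K(\zeta)$, and it has exactly one vertex of type $k$.

For another maximal simplex $\zeta'$ it follows that $K(\zeta)\subset K(\zeta')$. By symmetry these sets are equal. So $k$ must be a type of $\zeta'$. Every maximal simplex of $L_0$ thus contains the vertex of type $k$. ∎

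**Proposition 4.5.** *Let $I$ be connected and not spherical. Put $a^0_i=m_0(v_i)$, and suppose that $\partial_ia^0\ge0$ at level $0$ for all $i$. Suppose also that the only vertices of $\mathsf A_0$ with $m_0\le a^0$ are those of $c_0$. Then $\mathsf A$ is contractible.*

*Proof.* Put $a^l=0$ for $l<0$, and choose $\lambda$ positive on $I$. Filter $\mathsf A_l$ by the full subcomplexes where $m_l\le a^l+t\lambda$, for $t\ge0$. They change only at a discrete set of values of $t$. At $t=0$ we get $\mathsf A_{l+1}$ if $l<0$, and $c_0$ if $l=0$.

Let $t>0$, and let $\zeta$ be a nonempty simplex on which $m_l=a^l+t\lambda$. Since $m_l<a^l+t\lambda$ on $c_0$, Lemma 4.1 with $\eta=\emptyset$ shows that $L(\zeta,a^l+t\lambda)$ is nonempty. By Lemma 4.4 it is contractible. So all the inclusions $c_0\subset\mathsf A_0\subset\mathsf A_{-1}\subset\cdots$ are homotopy equivalences. Their union is $\mathsf A$. ∎

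**Lemma 4.6.** *Suppose that $\mathsf A$ is simply connected and that the $G_J$ with $J\ne I$ generate $G$. For each $J\ne I$, suppose that $G_Jc_0$ consists of all chambers containing its face, and that the stabilizer of $c_0$ in $G_J$ is $G_\emptyset$. Then the stabilizer of $c_0$ in $G$ is $G_\emptyset$.*

*Proof.* The pairs $(J,gG_J)$ with $J\ne I$ form a connected poset. Send each pair to its face, a nonempty simplex of $\mathsf A$. The pairs containing $(J,G_J)$ correspond bijectively to the nonempty subsets of its face $\tau$. The pairs contained in it map onto the simplices containing $\tau$, by hypothesis.

This last map is also injective. Indeed, suppose that $g\in G_J$ fixes the face of $G_{J'}c_0$, where $J'\subset J$. Then $gc_0=g'c_0$ for some $g'\in G_{J'}$, so $g\in g'G_\emptyset\subset G_{J'}$.

Our map is therefore a covering of the barycentric subdivision of $\mathsf A$. Hence it is bijective. ∎

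## 5. Faithfulness and image of the categorical action

### 5.1. A spherical configuration

**Proposition 5.1.** *Let $X$ be a formal surface for which $I$ is connected and spherical. An element of $B_{\tilde I}$ that fixes every $S_i$ is trivial.*

*Proof.* We use the indecomposable vector bundles $V_i$, $i\in\tilde I$, of [VdB, §3]. They have rank $\delta_i$ and satisfy $\operatorname{Hom}^{>0}(V_i,V_j)=0$. Every object of $\mathcal D$ is a minimal bounded complex of sums of them. For compact $A$,
$$\hom^{n+1}(V_i,A)=[H^n_IA:S_i]=\hom^{1-n}(A,V_i).\tag{5.1}$$
In particular $V_i\in\mathcal A_I$ has no nonzero subobject or quotient in $\mathcal F$.

Apply Section 4 to the index set $\tilde I$, with $e_i\cdot e_j=-\chi(S_i,S_j)$, to the group $B_{\tilde I}$ and to its subgroups $B_F$. The vertices of type $i$ are the isomorphism classes of the objects $gV_i$. For $\nu\in\mathbb N^{\tilde I}$, put
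$$E_0=\bigoplus_i S_i^{\oplus\nu_i},\qquad m_l(gV_i)=\hom^{l+1}(gV_i,E_0),\qquad b=0.$$
We claim that this is a height. For a residue $gB_Fc_0$ write $E=g^{-1}E_0[l]$.

*(H1).* If the face lies in $\mathsf A_l$, the negative part of $E$ for the heart $\mathcal A_I$ lies in $\mathcal N_F$. By Lemma 2.2(1),(3), a power of $T_{w_0}$ moves $E$ into $\mathcal D_I^{\ge0}$.

*(H2).* Take a strict barrier, with $gc_0$ in $\mathsf A_l$, and put $\xi=\sum a_i[S_i]$. Let $v=g'V_i\in\mathsf A_l$ be in the link of $\eta$, where $\eta\subset g'c_0$. Put $N=g^{-1}g'V_i$.

Since $N\cong V_i$ modulo $\mathcal N$, the object $V_i$ is a subquotient of $H^0_IN$. So there are triangles
$$N_-\to N'\to V_i,\qquad N'\to N\to N_+,$$
with $N_-\in\mathcal D_I^{\le0}$ and $N_+\in\mathcal D_I^{\ge0}$ compact.

Let $k$ be a type of $\eta$. Then $g^{-1}g'$ fixes $V_k$, so $\operatorname{Hom}^{>0}(V_k,N)=0$. As $\operatorname{Hom}^{\ge2}(V_k,N')=0$, we get $\operatorname{Hom}^{>0}(V_k,N_+)=0$. Dually $\operatorname{Hom}^{>0}(N_-,V_k)=0$. By (5.1), $S_k$ does not occur in the cohomology of $N_\pm$.

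Thus every simple $S_j$ that does occur has $-\chi(S_j,\xi)=\partial_ja\ge0$. Proposition 3.2 gives
$$m_l(v)\ge a_i+\sum_j[H^0_IN_-\oplus H^0_IN_+:S_j]\,\partial_ja\ge a_i .$$
If equality holds and $\partial_ia>0$, then $\operatorname{Hom}^1(V_i,N_-)=0=\operatorname{Hom}^1(N_+,V_i)$. So $V_i$ is a summand of the indecomposable object $N$, and $v=gV_i$. This proves (H2).

*Residues.* For $F\ne\tilde I$, take $\nu=(p\delta_i-u_i)_i$, where $u\in\mathbb Z^F$ satisfies $u\cdot e_f<0$ for $f\in F$, and $p\gg0$. By Proposition 4.3, $B_Fc_0$ consists of all chambers containing its face.

*Contractibility.* Take $\nu_i=\delta_i$. Let $N=gV_i\in\mathsf A_0$ have $m_0\le\delta_i$. Its minimal complex lies in degrees $\le0$, and the term $N^0$ has rank $m_0$. The cokernel of $N^{-1}\to N^0$ has rank $\delta_i$, so this map is zero. By indecomposability $N$ is one of the $V_j$. Being isomorphic to $V_i$ modulo $\mathcal F$, it is $V_i$. So Proposition 4.5 applies.

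An element of $B_F$ that fixes $c_0$ fixes all the $S_i$, by (5.1), and so is trivial by [BT]. By Lemma 4.6, $c_0$ has trivial stabilizer in $B_{\tilde I}$. Finally, an element that fixes all the $S_i$ preserves the functions $m_l$. By the preceding paragraph it fixes $c_0$. ∎

### 5.2. An arbitrary configuration

Let $X$ be any formal surface. An exact $\Bbbk$-linear autoequivalence $\Phi$ of $\mathcal D$ is *vertical* if $\Phi\mathcal N=\mathcal N$ and $\Phi$ acts on the objects of $\mathcal D/\mathcal N$ as the tensor product with a line bundle. The elements of $\hat{\mathcal B}_X$ act by vertical autoequivalences.

We apply Section 4 to the group of all vertical autoequivalences, to the images of the $G_J$, and to the intersection form. The vertex $\Phi v_i$ is the function $\ell_i\circ\Phi^{-1}$ on torsion complexes, labelled by $i$.

**Lemma 5.2.** *Let $\Phi$ be vertical.*

1. *If $\ell_i(\Phi\mathcal O_{D_x})=0$ for almost all $x\in C_i$, then $\Phi v_i=v_i$.*
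2. *We have $\Phi c_0=c_0$ if and only if $\Phi\mathcal O_x\cong\mathcal O_x$ for all closed points $x$.*

*Proof.* (1) For almost all $x\in C_i$, the sheaf $H^0\Phi\mathcal O_{D_x}$ has a summand supported at $x$, with cycle $D_x$. By (2.1)–(2.3), every torsion complex $E$ satisfies
$$\ell_i(\Phi^{-1}E)=\hom^1(\Phi\mathcal O_{D_x},E)\ge\ell_i(E),$$
where $x$ is general.

Taking for $E$ the shifts of $\Phi\mathcal O_{D_y}$, we see that $C_i$ is not in the support of this object. It is indecomposable, so it is supported at $y$ whenever $y\in C_i$ is a smooth point of $C$. The displayed equality then gives $\ell_i(\Phi^{-1}\mathcal O_{D_y})=0$. So $\Phi^{-1}$ satisfies the hypothesis too, and this gives the opposite inequality.

(2) If $\Phi$ fixes all skyscraper sheaves, it preserves supports, and (1) applies.

Conversely, let $\Phi c_0=c_0$. Then $\Phi\mathcal O_x$ has finite support, scalar endomorphisms and no negative self-extensions. So it is some $\mathcal O_y[n]$ [H, Lemma 4.5]. The indecomposable object $\Phi\mathcal O_{D_x}$ has finite support containing $x$, whence $y=x$. It follows that near $x$ the object $\Phi\mathcal O_X$ is a line bundle shifted by $n$. As $\Phi$ is vertical, $n=0$. ∎

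Choose smooth points $y_i\in C_i$ of $C$, and put
$$E_0=\bigoplus_i\mathcal O_{D_{y_i}},\qquad m_l(\Phi v_i)=\ell_i(\Phi^{-1}E_0[l]),\qquad b=(1,\dots,1).$$

**Lemma 5.3.** *These data form a height.*

*Proof.* Let $R=\Phi G_Jc_0$ be a residue of spherical type with face in $\mathsf A_l$. Put $E=\Phi^{-1}E_0[l]$.

*(H1).* We show that $hE$ is admissible for some $h\in B_{\tilde J}$. Choose $\Sigma$ as in §2.3, containing the supports of the $H^nE$ for $n<0$ and of the finite length subsheaves of $H^0E$. It suffices to find $h$ with $hE\in\mathcal D_\Sigma^{\ge0}$.

Suppose that there is none. Let $q<0$ be maximal such that $hE\in\mathcal D_\Sigma^{\ge q}$ for some $h$. For such an $h$, the object $M=H^q_\Sigma hE$ lies in $\mathcal F$. For each connected component $\kappa$ of $\Sigma$, let $n_\kappa$ be the minimum of $[M:S_i]/\delta_i$ over the simples of $\kappa$. Choose $h$ so that $n=\sum n_\kappa$ is minimal, and then so that as many simples as possible attain their minimum. The other simples form a spherical set $F\subset\tilde J$.

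If $n=0$, then $M\in\mathcal N_F$. So $T_{w_0}hE\in\mathcal D_\Sigma^{\ge q+1}$, a contradiction.

Suppose that $n>0$, and put $\xi=\sum n_\kappa[\mathcal O_{x_\kappa}[-1]]$ with $x_\kappa\in\kappa$. The group $B_F$ does not change multiplicities outside $F$. By our choice of $h$, the data $hE[q]$, $F$, $\xi$ therefore satisfy the hypothesis of Proposition 3.2.

Take $N=h\Phi^{-1}\mathcal O_X$. Its cohomology is compact except in degree $0$, where it has rank one. So $-\chi(H^j_\Sigma N,\xi)=\delta_{j0}n$. On the other hand
$$\operatorname{Hom}^r(N,hE[q])=\operatorname{Hom}^{r+q+l}(\mathcal O_X,E_0).$$
For $r\le1$ this space contains no nonzero compact morphism, since $r+q+l\le0$ and $E_0$ has no nonzero compact subsheaf. Proposition 3.2 gives $0\ge n$, a contradiction.

*(H2).* Take a strict barrier $(R,\eta,a)$. By the above we may assume that $E$ is admissible. Put
$$\xi=\sum_i a_iC_i+\delta_{l0}\sum_i D_{y_i},$$
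so that $\xi\cdot C_i=\partial_ia$. Strictness gives the hypothesis on $E$ in Proposition 3.3.

Let $v=\Psi v_i\in\mathsf A_l$ be in the link of $\eta$, where $\eta\subset\Psi c_0$. Put $N=\Phi^{-1}\Psi\mathcal O_{D_x}$. For almost all $x\in C_i$, (2.3) gives $\operatorname{Hom}^{\le0}(N,E)=0$ and $\hom^1(N,E)=m_l(v)$.

If $k$ is a type of $\eta$, then $\Phi v_k=\Psi v_k$, so $C_k$ is not in the support of $N$. Hence Proposition 3.3 applies, and
$$m_l(v)\ge a_i+\sum_k\ell_k(N)\,\partial_ka\ge a_i .$$
If equality holds and $\partial_ia>0$, then $\ell_i(N)=0$ for almost all $x$. Lemma 5.2(1) gives $v=\Phi v_i$. ∎

**Proposition 5.4.** *For every $J\subset I$, the residue $G_Jc_0$ consists of all chambers containing its face. In particular, for every vertical $\Phi$ there is $g\in\hat{\mathcal B}_X$ such that $g^{-1}\Phi$ fixes all skyscraper sheaves. If $I$ is connected and not spherical, $\mathsf A$ is contractible.*

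*Proof.* We have $m_0=0$ on $c_0$, and $\partial_i0=1$ at level $0$. So Proposition 4.3 applies to every $J$. The case $J=I$, together with Lemma 5.2(2), gives the second claim. The barrier $(\{c_0\},\emptyset,0)$ shows that the only vertices of $\mathsf A_0$ with $m_0=0$ are those of $c_0$. So Proposition 4.5 applies. ∎

**Theorem 5.5.** *Let $X$ be projective or formal. If $g\in\hat{\mathcal B}_X$ fixes all skyscraper sheaves, then $g=t_L$ for a line bundle $L$. In particular the action is faithful.*

*Proof.* We use induction on the number of curves in a word for $g$. By Lemma 1.1 we may replace $X$ by its completion along these curves. Thus $X$ is formal and all the $C_i$ are $(-2)$-curves. The group is then a product over the connected components, so we may assume that $I$ is connected.

Suppose that $I$ is not spherical, so that $|I|\ge2$. By induction and Lemma 5.2(2), the stabilizer of $c_0$ in $G_J$ is $G_\emptyset$ for every $J\ne I$. By Proposition 5.4, Lemma 4.6 applies to $G=\hat{\mathcal B}_X$. It gives $g\in G_\emptyset$.

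Suppose that $I$ is spherical, so that $\operatorname{Pic}X=\mathbb Z^I$. Since $g$ fixes all skyscraper sheaves, it is t-exact and $g\mathcal O_X$ is a line bundle. After multiplying by some $t_L$, we may assume that $g\mathcal O_X\cong\mathcal O_X$. Then $g$ preserves cycles and Euler characteristics, so it acts trivially on $\Lambda$. The group $W_I\ltimes\mathbb Z^I$ acts faithfully on $\Lambda$, so $g\in B_{\tilde I}$. Moreover $g$ preserves $\mathcal T$, and hence $\mathcal F$. It thus permutes the $S_i$, and it fixes them because their classes are distinct. By Proposition 5.1, $g=1$.

For the last claim, note that $t_L\mathcal O_X\cong\mathcal O_X$ only if $L$ is trivial. ∎

**Remark 5.6.** The faithfulness theorem of [GTW] follows from the case of a chain. In their notation, let $\beta\rho^m$ act trivially, with $\beta$ a word in the $\sigma_i$. Its determinant on the Grothendieck group has the form $\pm t^es^{-m}$, so $m=0$. Extend scalars to $\overline{\mathbb F}_2$, where signs play no role. Graded by path length, $R_n$ becomes the Ext-algebra of the $S_i$ on the $A_{n-1}$ resolution, which is formal by Koszul duality. Totalizing complexes sends their projectives to the $S_i$, up to shift, and their functors to the $T_i$. So $\beta$ fixes the $S_i$, and $\beta=1$ by Proposition 5.1.

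### 5.3. The image on a projective surface

**Theorem 5.7.** *Let $X$ be a smooth projective surface. An autoequivalence $\Phi$ of $D^b(X)$ comes from $\hat{\mathcal B}_X$ if and only if $\Phi\mathcal O_x\cong\mathcal O_x$ for all $x$ in a dense open subset $U$.*

*Proof.* Each generator has this property. Conversely, suppose that $\Phi$ has it. By Orlov's theorem $\Phi$ has a Fourier–Mukai kernel $\mathcal K$, and the support of $\mathcal K$ contains the diagonal $\Delta$.

For $x\notin U$, the support of $\Phi\mathcal O_x$ is connected, contains $x$ and avoids $U$. Since $\Phi\mathcal O_x\otimes\omega_X\cong\Phi\mathcal O_x$, the bundle $\omega_X$ has degree zero on each curve in this support.

Let $C$ be the union of the curves in $X\setminus U$ on which $\omega_X$ has degree zero. For $x\in C$, the object $\Phi\mathcal O_x$ is supported on $C$. For $x\notin C$ it is supported at $x$, so it is a shift of $\mathcal O_x$. This shift is locally constant, hence zero. Therefore $\mathcal K$ is supported on $\Delta\cup(C\times C)$, and away from $C\times C$ it agrees with $\Delta_*L$ for some $L\in\operatorname{Pic}X$. The same is true of the inverse kernel. If $C$ is empty we are done.

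Let $\hat X$ be the completion of $X$ along $C$. It is a formal surface. On $\Delta\cup(C\times C)$ the two projections are proper and give the same preimage of $C$. The completed kernels thus define functors on $D^b_{\rm coh}(\hat X)$. They are mutually inverse, because completion commutes with proper direct images. The resulting autoequivalence $\hat\Phi$ agrees with $\Phi$ on compact objects. It is vertical, because $\mathcal K\cong\Delta_*L$ modulo objects supported on $C\times C$.

By Proposition 5.4, there is $g\in\hat{\mathcal B}_{\hat X}$ such that $g^{-1}\hat\Phi$ fixes all skyscraper sheaves. By (1.1) we may take $g$ to be a word in the $\sigma_{i,r}$, and this word also acts on $D^b(X)$. Now $g^{-1}\Phi$ fixes every $\mathcal O_x$ on $X$. So it is the tensor product with a line bundle [H, Corollary 5.23]. ∎

Proposition 2.1 and Theorems 5.5 and 5.7 prove the theorem of the introduction.

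*Proof of the Corollary.* By Uehara's trichotomy [U], for such a surface every component of the support of a kernel which dominates $X$ has dimension two. An autoequivalence therefore sends a general $\mathcal O_x$ to $\mathcal O_{f(x)}[n]$, where $f$ is birational. The map $f$ is a $K$-equivalence [K], and so an automorphism, since $X$ is a surface.

Sending the autoequivalence to $(f,n)$ defines a homomorphism to $\operatorname{Aut}X\times\mathbb Z$, split by direct images and shifts. Its kernel is $\hat{\mathcal B}_X$, by Theorems 5.5 and 5.7. ∎
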